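\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{oss}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}

\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\begin{document}

\title{Weak uniqueness for diffusions \\ in two-phase media of arbitrary geometry, \\
and its failure for three phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We study uniqueness in law for uniformly elliptic It\^o equations in $\R^d$ with measurable coefficients.
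We first prove that it holds, from every starting point, if the values of the diffusion matrix lie locally in
an ellipsoid of positive definite matrices. The ellipsoid may have any dimension and shape. In particular,
the martingale problem is well posed for every medium made of two phases, whatever the space dimension, the
contrast, and the Borel set in space-time occupied by each phase. We then construct, for every $d\ge3$, a
time-independent diagonal diffusion matrix with three values for which uniqueness fails. Together, these results
determine which linear spaces of diagonal matrices, and which symmetry classes of matrices, guarantee uniqueness.
\end{abstract}

\section{Introduction}\label{intro}

A particle diffusing in an inhomogeneous medium is commonly described by the It\^o equation
\begin{equation}\label{sde}
dX_t=\sqrt{2a(t,X_t)}\,dW_t+b(t,X_t)\,dt,\qquad X_s=x\in\R^d,
\end{equation}
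whose generator is $a:D^2+b\cdot\nabla$. We assume that $a$ and $b$ are bounded and Borel measurable, and that
the symmetric matrix $a$ is uniformly positive definite. Then \eqref{sde} has a weak solution (see \cite{Kr80}).
Its law is unique if $a$ is continuous, if $d=1$, or if $d=2$ and $a$ does not depend on time (see \cite{SV}).
For $d\ge3$, Nadirashvili \cite{Nad} showed that uniqueness can fail (see also \cite{Saf99}).

The known uniqueness theorems for discontinuous $a$ in higher dimensions are mainly of two kinds. Those of the first
kind restrict the \emph{geometry} of the discontinuities. They cover matrices that are constant on finitely many
polyhedra \cite{BP}, matrices that are continuous off a very small or very special set \cite{CEF,Kr04,Saf94}, and
matrices that are irregular in only one space direction \cite{Kim,KK}. Those of the second kind restrict the
\emph{size} of the discontinuities by a condition in the spirit of Cordes \cite{Cor} and Talenti \cite{Tal}. We refer
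to \cite{Dok} for such conditions, for some alternatives, and for their application to diffusions. Up to a scalar
factor, the Cordes condition places $a$ in a Frobenius ball of radius less than one about the identity.

The simplest discontinuous medium consists of two materials,
\begin{equation}\label{twophase}
a=A\quad\mbox{on }\Gamma,\qquad a=B\quad\mbox{off }\Gamma,
\end{equation}
where $A$ and $B$ are constant matrices. To our knowledge, uniqueness has been open even in this case when the
Borel set $\Gamma$ and the contrast are arbitrary. Results of the first kind do not apply to a general $\Gamma$.
Moreover, a matrix in the Cordes ball has at most one small eigenvalue. Hence, for $d\ge4$ and large $\Lambda$, no
linear change of variables and no scalar factors bring both $I$ and ${\rm diag}(1,1,\Lambda,\dots,\Lambda)$ into that
ball. The question for \eqref{twophase}, and the corresponding one for diagonal matrices, are instances of the
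following problem.

\vspace{4mm}\noindent
\textbf{(WU)}\quad For which sets of matrices is \eqref{sde} unique in law for every bounded, uniformly
elliptic, Borel coefficient $a$ with values in that set?

\vspace{4mm}
We prove that every ellipsoid consisting of positive definite matrices has this property. Since a segment is an
ellipsoid, this settles the two-phase problem in all dimensions, also for time-dependent $\Gamma$ and continuous
$A$ and $B$. In the opposite direction, we prove that uniqueness can fail for a time-independent diagonal matrix with
three values. So two is the largest number of phases that is always allowed when $d\ge3$.

For time-independent coefficients we obtain a complete answer to \textbf{(WU)} in two families. A linear space of
diagonal matrices guarantees uniqueness if and only if its dimension is at most two. The matrices invariant under
a group of orthogonal maps guarantee uniqueness if and only if $\R^d$ is the sum of at most two irreducible
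subspaces. For the trivial group, this is the known distinction between $d\le2$ and $d\ge3$. We do not
solve \textbf{(WU)} for arbitrary sets.

The uniqueness proof pairs two $L^2$ estimates. One bounds the Hessian of solutions of the backward equation. It is
the classical Cordes argument, and an estimate of this type for two arbitrary operators was used by Brezis and
Evans \cite{BE} for the Bellman equation. By itself it does not justify It\^o's formula, for which Krylov's
estimate requires second derivatives in $L^{d+1}$. The other estimate closes this gap: the law of \emph{every} weak
solution has a square integrable density away from the initial time. It combines the positivity of the law with the
$H^{-1}$ method for nonlinear diffusion (cf.\ \cite{BC}) and with Nash's Fourier splitting \cite{Nash}.

The counterexample follows the strategy of \cite{Nad,Saf99}, namely, to produce two approximations of one coefficient
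with different limits. We build them from iterated laminates, a tool familiar from homogenization and convex
integration (see \cite{BLP,MS}, and \cite{CTW} for a recent use in nondivergence equations). The main point is an
explicit rule that refines two different media simultaneously until they coincide.

Section~\ref{known} fixes the notation and lists the results that we quote. Section~\ref{estimates} contains the
two $L^2$ estimates. In Section~\ref{main} we prove the uniqueness theorem, construct the counterexample, and deduce
the classification. The letters $C$ and $c$ denote positive constants that may change from line to line and never
depend on the approximation parameters.

\section{Notation and known results for the martingale problem}\label{known}

We write $\Sym$ for the space of real symmetric $d\times d$ matrices, with the inner product $M:N=\tr(MN)$. The norm of
$L^2(\R^d)$ is $\|\cdot\|$, also for vector and matrix valued functions. We put
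$\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ and normalize the measure $d\xi$ so that the Fourier transform is an
isometry. The coordinate process on $C([0,\infty);\R^d)$ is denoted by $X$. Our standing assumption is the following.

\begin{description}
\item[(H1)] The maps $a:[0,\infty)\times\R^d\to\Sym$ and $b:[0,\infty)\times\R^d\to\R^d$ are Borel, $b$ is bounded,
and $\nu I\le a\le\nu^{-1}I$ for some $\nu>0$.
\end{description}

\begin{defn}
A probability measure $\PP$ on $C([0,\infty);\R^d)$ is a solution for $(a,b)$ from $(s,x)$ if
$\PP(X_t=x\mbox{ for }t\le s)=1$ and
\[
\varphi(X_t)-\int_s^t\big(a:D^2\varphi+b\cdot\nabla\varphi\big)(\tau,X_\tau)\,d\tau,\qquad t\ge s,
\]
is a $\PP$-martingale for every $\varphi\in C_c^\infty(\R^d)$. The pair $(a,b)$ is well posed if there is exactly one
solution from every $(s,x)$.
\end{defn}

\noindent
The solutions are exactly the laws of the weak solutions of \eqref{sde}. The martingale property extends in the
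usual way to time-dependent test functions of class $C_b^{1,2}$. We omit $b$ from the notation when it is zero.

\begin{thm}\label{quoted}
Assume \textbf{(H1)}.
\begin{description}
\item[(i)] {\rm(\cite[Chapter 2]{Kr80})} A solution exists from every $(s,x)$. If $b=0$, every solution satisfies
\begin{equation}\label{krylov}
\E\int_s^T|f(t,X_t)|\,dt\le C\,\|f\|_{L^{d+1}((s,T)\times\R^d)}
\end{equation}
for all Borel functions $f$, with $C$ depending only on $d$, $\nu$ and $T-s$.
\item[(ii)] {\rm(\cite{KS})} A bounded classical solution of $u_t+a:D^2u=-f$ in $[0,T+1]\times\R^d$ satisfies
$\|u\|_{C^\alpha([0,T]\times\R^d)}\le C(\sup|u|+\sup|f|)$, where $\alpha>0$ and $C$ depend only on $d$ and $\nu$.
\item[(iii)] {\rm(\cite[Section 6.2]{SV})} If, for every $(s,x)$, all solutions from $(s,x)$ have the same one-time
marginals, then $(a,b)$ is well posed.
\item[(iv)] {\rm(\cite[Sections 6.4 and 6.6]{SV})} If $a$ is well posed, so is $(a,b)$. If every point of
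$[0,\infty)\times\R^d$ has a neighborhood on which $a$ agrees with a well-posed coefficient satisfying \textbf{(H1)},
then $a$ is well posed.
\item[(v)] {\rm(\cite[Section 6.5]{SV})} If $a=a(x)$ is well posed and $\sigma=\sigma(x)$ is a Borel function
lying between two positive constants, then $\sigma a$ is well posed.
\item[(vi)] {\rm(\cite{BP})} If $\R^d$ is divided into finitely many polyhedra and $a=a(x)$ is constant on each of
them, then $a$ is well posed.
\end{description}
\end{thm}

By \eqref{krylov}, the values of $a$ on a Lebesgue null set play no role. By \eqref{krylov} and mollification, compactly
supported $C^{1,1}$ functions are also admissible test functions when $b=0$. We record one more standard
consequence.

\begin{lem}\label{limit}
Let $a_n=a_n(x)$ satisfy \textbf{(H1)} with a common $\nu$, and let $\PP_n$ be a solution for $a_n$ from $(0,0)$.
Then $\{\PP_n\}$ is tight. If $\PP_n\to\PP$ weakly and $f_n\to f$ in $L^{d+1}(\R^d)$, then
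\begin{equation}\label{pass}
\E_n\Big[F\int_{t_1}^{t_2}f_n(X_t)\,dt\Big]\to\E\Big[F\int_{t_1}^{t_2}f(X_t)\,dt\Big]
\end{equation}
for $0\le t_1<t_2$ and every bounded continuous function $F$ of the path. In particular, if $a_n\to a$ almost
everywhere, then $\PP$ is a solution for $a$.
\end{lem}

\begin{proof}
Tightness follows from the bound $\E_n|X_t-X_\tau|^4\le C|t-\tau|^2$. For $f_n=f\in C_c(\R^d)$, \eqref{pass} is
the definition of weak convergence. Thus $\PP$ inherits \eqref{krylov} for such $f$, and hence for all Borel
$f=f(x)$. The general case of \eqref{pass} follows by density. For the last assertion, take
$f_n=a_n:D^2\varphi$ and let $F$ depend only on the path up to time $t_1$.
\end{proof}

We next introduce the condition on the values of $a$.

\begin{defn}
An ellipsoid is a set of the form
\begin{equation}\label{ell}
\cE=\Big\{A_0+\sum_{j=1}^m\theta_jA_j:\ \theta\in\R^m,\ |\theta|\le1\Big\},\qquad A_0,\dots,A_m\in\Sym,
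\end{equation}
where $|\theta|$ is the Euclidean norm. It is called positive if all its elements are positive definite.
\end{defn}

\begin{description}
\item[(H2)] Every point of $[0,\infty)\times\R^d$ has a neighborhood on which $a$ takes its values in a positive ellipsoid.
\end{description}

\noindent
The matrices $A_j$ need not be linearly independent. Choosing $\theta$ of least norm, we may regard it as an affine function
of the element of $\cE$ that it represents. Put $q(\xi):=(A_j\xi\cdot\xi)_{j=1}^m\in\R^m$. The minimum of
$M\xi\cdot\xi$ over $M\in\cE$ is $A_0\xi\cdot\xi-|q(\xi)|$. By compactness of the unit sphere, $\cE$ is therefore
positive if and only if $A_0>0$ and there is $\kappa\in(0,1)$ with
\begin{equation}\label{kappa}
|q(\xi)|\le\kappa\,A_0\xi\cdot\xi\qquad\forall\,\xi\in\R^d.
\end{equation}

\begin{lem}\label{fatten}
Every positive ellipsoid lies in the interior, relative to $\Sym$, of another positive ellipsoid.
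\end{lem}

\begin{proof}
Let $\{N_l\}$ be an orthonormal basis of $\Sym$. Consider the ellipsoid with center $A_0$ generated by the matrices
$(1+\varepsilon)A_j$, $1\le j\le m$, and $\varepsilon N_l$. By \eqref{kappa}, it is positive for small $\varepsilon>0$.
It contains every matrix whose distance from $\cE$ is at most $\varepsilon\,(1-(1+\varepsilon)^{-2})^{1/2}$.
\end{proof}

\section{Estimates for the forward and backward equations}\label{estimates}

In this section we work under the following global version of \textbf{(H2)}.

\begin{description}
\item[(H2*)] The drift vanishes, and $a$ takes all its values in one positive ellipsoid $\cE$ with center $A_0=I$.
\end{description}

\noindent
Thus $a=I+\sum_j\theta_jA_j$ with a Borel function $\theta=\theta(t,x)$ such that $|\theta|\le1$, and
$|q(\xi)|\le\kappa|\xi|^2$. The first estimate applies to an arbitrary solution. We do not assume that it is
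Markovian or that it arises from an approximation.

\begin{lem}\label{forward}
Assume \textbf{(H1)} and \textbf{(H2*)}. Let $\PP$ be a solution from $(s,x)$, and let $\mu_t$ be the law of $X_t$.
Then the measure $\mu_t\,dt$ has a density $z$ on $(s,\infty)\times\R^d$, and
\begin{equation}\label{L2}
\int_\tau^T\|z(t)\|^2\,dt\le C\,e^{2(T-s)}\,(\tau-s)^{-d/2}\qquad\mbox{for }s<\tau<T,
\end{equation}
where $C$ depends only on $d$ and $\kappa$.
\end{lem}

\begin{proof}
We may assume that $s=0$.

\vspace{2mm}\noindent{\itshape Step 1. Regularization.}
Let $\rho_\varepsilon$ be the centered Gaussian density with covariance $\varepsilon I$, and put
\[
z_\varepsilon(t):=\rho_\varepsilon*\mu_t,\qquad y_\varepsilon(t):=\rho_\varepsilon*\big(\theta(t,\cdot)\,\mu_t\big).
\]
Both functions belong to $L^2(\R^d)$, the second with values in $\R^m$. Since $\rho_\varepsilon$ and $\mu_t$ are
nonnegative and $|\theta|\le1$, we have $|y_\varepsilon|\le z_\varepsilon$ pointwise. In particular,
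\begin{equation}\label{dom}
\|y_\varepsilon(t)\|\le\|z_\varepsilon(t)\|.
\end{equation}
We use the test function $e^{-ix\cdot\xi}$ in the martingale problem and multiply by $\widehat\rho_\varepsilon(\xi)$.
This shows that $\widehat z_\varepsilon(\cdot,\xi)$ is Lipschitz continuous and that
\[
\partial_t\widehat z_\varepsilon=-|\xi|^2\,\widehat z_\varepsilon-q(\xi)\cdot\widehat y_\varepsilon
\qquad\mbox{for a.e. }t>0.
\]
Consequently,
\begin{equation}\label{mode}
\partial_t|\widehat z_\varepsilon|^2
\le|\xi|^2\big(-2|\widehat z_\varepsilon|^2+2\kappa|\widehat z_\varepsilon||\widehat y_\varepsilon|\big)
\le|\xi|^2\big(-(2-\kappa)|\widehat z_\varepsilon|^2+\kappa|\widehat y_\varepsilon|^2\big).
\end{equation}

\vspace{2mm}\noindent{\itshape Step 2. The $H^{-1}$ inequality.}
Set
\[
H(t):=\int_{\R^d}\frac{|\widehat z_\varepsilon(t,\xi)|^2}{1+|\xi|^2}\,d\xi>0 .
\]
We divide \eqref{mode} by $1+|\xi|^2$ and integrate in $\xi$. This is legitimate because $|\widehat z_\varepsilon|$ and
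$|\widehat y_\varepsilon|$ are bounded by $\widehat\rho_\varepsilon$. By Plancherel's theorem and \eqref{dom},
\begin{equation}\label{Hineq}
H'\le-(2-\kappa)\big(\|z_\varepsilon\|^2-H\big)+\kappa\|y_\varepsilon\|^2
\le-2(1-\kappa)\|z_\varepsilon\|^2+2H .
\end{equation}

\vspace{2mm}\noindent{\itshape Step 3. A bound independent of the initial value.}
Since $|\widehat z_\varepsilon|\le1$, splitting the integral at $|\xi|=R$ gives
$H\le C_dR^d+R^{-2}\|z_\varepsilon\|^2$ for every $R>0$. The choice $C_dR^d=H/2$ yields
$\|z_\varepsilon\|^2\ge cH^{1+2/d}$. By \eqref{Hineq}, the function $G(t):=e^{-2t}H(t)$ satisfies
\begin{equation}\label{Gineq}
G'\le-2(1-\kappa)\,e^{-2t}\|z_\varepsilon\|^2\le-c\,G^{1+2/d}.
\end{equation}
Hence $(G^{-2/d})'\ge c$, and $G(\tau)\le C\tau^{-d/2}$ whatever the value of $G(0)$. Integrating the first
inequality in \eqref{Gineq} over $(\tau,T)$, we obtain \eqref{L2} for $z_\varepsilon$. As $\varepsilon\to0$, the
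functions $z_\varepsilon$ converge to $\mu_t\,dt$ in the sense of distributions. The assertion follows from weak
compactness in $L^2$.
\end{proof}

The second estimate concerns smooth coefficients. Suppose that $a$ is smooth with bounded derivatives, and let
$f\in C_c^\infty((0,T)\times\R^d)$. By classical parabolic theory, the problem
\begin{equation}\label{back}
u_t+a:D^2u=-f\quad\mbox{in }[0,\infty)\times\R^d,\qquad u=0\quad\mbox{for }t\ge T,
\end{equation}
has a smooth solution, all of whose derivatives are bounded and square integrable in $x$, uniformly in $t$. The
maximum principle gives $|u|\le T\sup|f|$.

\begin{lem}\label{backward}
If $a$ is smooth with bounded derivatives and satisfies \textbf{(H2*)}, then the solution of \eqref{back} obeys
\[
\|D^2u\|_{L^2((0,T)\times\R^d)}\le(1-\kappa)^{-1}\,\|f\|_{L^2((0,T)\times\R^d)}.
\]
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality, Plancherel's theorem and \eqref{kappa},
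\[
\|(a-I):D^2u\|^2\le\sum_{j=1}^m\|A_j:D^2u\|^2=\int_{\R^d}|q(\xi)|^2|\widehat u|^2\,d\xi\le\kappa^2\|\Delta u\|^2 .
\]
We multiply \eqref{back} by $\Delta u$ and integrate over $(0,T)\times\R^d$, which gives
\[
\frac12\|\nabla u(0)\|^2+\int_0^T\|\Delta u\|^2\,dt\le\int_0^T\big(\|f\|+\kappa\|\Delta u\|\big)\|\Delta u\|\,dt .
\]
The claim follows, since $\|D^2u\|=\|\Delta u\|$.
\end{proof}

\section{Weak uniqueness}\label{main}

We now turn to problem \textbf{(WU)}, beginning with the positive result.

\begin{thm}\label{unique}
Let $d\ge1$. If \textbf{(H1)} and \textbf{(H2)} hold, then $(a,b)$ is well posed.
\end{thm}

\begin{proof}
Suppose that $a$ takes its values in a positive ellipsoid $\cE$ on an open set. Replacing $a$ by the center of $\cE$
outside that set, we obtain a coefficient with values in $\cE$ everywhere. By Theorem~\ref{quoted}(iv), it suffices
to treat such coefficients, with $b=0$. After the change of variables $x\mapsto A_0^{-1/2}x$, we may thus assume
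\textbf{(H2*)}.

Extend $a$ by $I$ for $t<0$, and let $a_n$ be its mollifications in $(t,x)$. They take values in the convex set $\cE$ and
converge to $a$ almost everywhere. Fix $T>0$ and $f\in C_c^\infty((0,T)\times\R^d)$, and let $u_n$ solve \eqref{back} with
$a_n$ in place of $a$. By Theorem~\ref{quoted}(ii), a subsequence of the uniformly bounded functions $u_n$ converges
locally uniformly on $[0,T]\times\R^d$ to a bounded continuous function $u$. Note that $u$ has been defined without
reference to any solution of the martingale problem.

Let $\PP$ be any solution for $a$ from $(s,x)$, let $z$ be the density from Lemma~\ref{forward}, and let $s<\tau<T$.
Using $u_n$ as a test function on $[\tau,T]$, we find that
\begin{equation}\label{dual}
\E\int_\tau^Tf(t,X_t)\,dt-\E\,u_n(\tau,X_\tau)=\int_\tau^T\!\!\int_{\R^d}z\,(a-a_n):D^2u_n\,dx\,dt .
\end{equation}
By Lemma~\ref{backward}, the modulus of the right-hand side is at most
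\[
C\,\|z\,(a-a_n)\|_{L^2((\tau,T)\times\R^d)}.
\]
This tends to zero by \eqref{L2} and dominated convergence. We let first $n\to\infty$ and then $\tau\downarrow s$ in
\eqref{dual}, and obtain
\[
\E\int_s^Tf(t,X_t)\,dt=u(s,x).
\]
Since $T$ and $f$ are arbitrary, all solutions from $(s,x)$ have the same measure $\mu_t\,dt$. The map $t\mapsto\mu_t$ is
weakly continuous, so they have the same one-time marginals. Theorem~\ref{quoted}(i) and (iii) finish the proof.
\end{proof}

\begin{cor}[Two phases]\label{two}
Let $A,B:[0,\infty)\times\R^d\to\Sym$ be continuous, bounded and uniformly positive definite. Let
$\chi:[0,\infty)\times\R^d\to[0,1]$ be any Borel function, and let $b$ be bounded and Borel. Then
$(\chi A+(1-\chi)B,\,b)$ is well posed.
\end{cor}

\begin{proof}
The segment joining $A(s,x)$ and $B(s,x)$ is a positive ellipsoid with $m=1$. Lemma~\ref{fatten} and the continuity of $A$
and $B$ give \textbf{(H2)} near $(s,x)$.
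\end{proof}

Taking for $\chi$ the indicator of $\Gamma$, we obtain uniqueness for \eqref{twophase}. The choice $A=\nu I$,
$B=\nu^{-1}I$ covers all isotropic coefficients that are measurable in time and space.

For time-independent coefficients, a scalar factor is harmless, and it is natural to consider linear spaces of matrices.

\begin{defn}
Let $\cL\subset\Sym$ be a linear space containing a positive definite matrix. We call $\cL$ a uniqueness space if
every coefficient $a:\R^d\to\cL$ satisfying \textbf{(H1)} is well posed. The base of $\cL$ is the compact convex set
\[
\cK(\cL):=\{M\in\cL:\ M\ge0,\ \tr M=1\}.
\]
\end{defn}

\begin{cor}\label{round}
If $\cK(\cL)$ is an ellipsoid, then $\cL$ is a uniqueness space. This is the case whenever $\dim\cL\le2$.
\end{cor}

\begin{proof}
Since $\cK(\cL)$ contains a positive definite matrix, its relative interior consists exactly of its positive definite
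elements. By \textbf{(H1)}, the values of $a/\tr a$ lie in a compact subset of this relative interior. They thus lie in
a slightly smaller concentric ellipsoid, which is positive. Now apply Theorem~\ref{unique} and Theorem~\ref{quoted}(v).
If $\dim\cL\le2$, the base is a point or a segment.
\end{proof}

\vspace{3mm}\noindent
\textbf{Laminated coefficients.}
From now on, the coefficients do not depend on time, $b=0$, and solutions start from $(0,0)$. We call $a$
\emph{simple} if it is constant and positive definite on each of finitely many disjoint open convex polyhedra, called
cells, which cover $\R^d$ up to a null set. By Theorem~\ref{quoted}(vi), a simple coefficient has a unique solution
$\PP^a$.

Let $a$ be simple, and let $\Pi$ be a bounded cell on which $a=M$. Let $\xi\ne0$, positive definite matrices
$M_1,\dots,M_l$, and weights $p_i>0$ with $\sum_ip_i=1$ be such that
\begin{equation}\label{hom}
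\sum_{i=1}^lp_i\,\frac{M-M_i}{M_i\xi\cdot\xi}=0 .
\end{equation}
Let $S:\R\to\Sym$ be $1$-periodic and equal to $M_1,\dots,M_l$ on consecutive intervals of lengths $p_1,\dots,p_l$.
We define simple coefficients $a_N$ by
\[
a_N(x):=S(Nx\cdot\xi)\quad\mbox{in }\Pi,\qquad a_N:=a\quad\mbox{outside }\Pi .
\]
As $N\to\infty$, the volume fraction of $\Pi$ occupied by the layers with index $i$ tends to $p_i$. The next lemma is a
local form of the classical homogenization formula for layered media (cf.\ \cite{BLP}).

\begin{lem}\label{laminate}
If \eqref{hom} holds, then $\PP^{a_N}\to\PP^a$ weakly as $N\to\infty$.
\end{lem}

\begin{proof}
By \eqref{hom}, the periodic function $(M-S)/(S\xi\cdot\xi)$ has mean zero. It is therefore the second derivative of a
periodic function $\Psi\in C^{1,1}(\R;\Sym)$. For $\varphi\in C_c^\infty(\R^d)$ and $\zeta\in C_c^\infty(\Pi)$ with
$0\le\zeta\le1$, we put
\[
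\varphi_N(x):=\varphi(x)+N^{-2}\,\zeta(x)\,\Psi(Nx\cdot\xi):D^2\varphi(x).
\]
Then $\varphi_N\to\varphi$ uniformly and, almost everywhere,
\begin{align*}
a_N:D^2\varphi_N&=a_N:D^2\varphi+\zeta\,(M-a_N):D^2\varphi+O(N^{-1})\\
&=a:D^2\varphi+(1-\zeta)(a_N-a):D^2\varphi+O(N^{-1}).
\end{align*}
For fixed $\varphi$ and $\zeta$, the remainder is uniform in $x$. Let $\PP$ be a limit point of $\{\PP^{a_N}\}$, and let $F$ be
a bounded continuous function of the path up to time $t_1<t_2$. We use the test function $\varphi_N$ under $\PP^{a_N}$. By
\eqref{krylov} and Lemma~\ref{limit},
\[
\Big|\E\Big[F\Big(\varphi(X_{t_2})-\varphi(X_{t_1})-\int_{t_1}^{t_2}(a:D^2\varphi)(X_t)\,dt\Big)\Big]\Big|
\le C\,\|1-\zeta\|_{L^{d+1}(\Pi)},
\]
where $C$ does not depend on $\zeta$. The right-hand side can be made arbitrarily small. Hence $\PP$ is a solution
for $a$, that is, $\PP=\PP^a$. Tightness gives the convergence of the whole sequence.
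\end{proof}

\vspace{3mm}\noindent
\textbf{Simultaneous refinement of two media.}
We will laminate two coefficients with the same layers. The algebra behind this is independent of the dimension.

A \emph{state} is a pair $(g,h)\in(0,\infty)^3\times\R^3$. A \emph{splitting} of $(g,h)$ in the direction
$k\in\{1,2,3\}$ is a finite family of states $(g^i,h^i)$ with weights $p_i>0$ such that
\begin{equation}\label{split}
\sum_ip_i=1,\qquad\sum_ip_i\,(g^i,h^i)=(g,h),\qquad g^i_k=g_k\ \mbox{ and }\ h^i_k=h_k\ \mbox{ for all }i .
\end{equation}
A \emph{splitting tree} is a finite or infinite rooted tree of states in which the children of each node, unless it is a
leaf, form a splitting of that node. The weight of a node is the product of the weights along the path from the root.
We write $\one:=(1,1,1)$ and, for $L>0$,
\[
v^i:=\one+Le_i\quad(i=1,2,3),\qquad
\mathcal C_L:=\Big\{\sum_{i=1}^3y_iv^i:\ y_i\ge0\Big\}\setminus\{0\}.
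\]

\begin{prop}\label{tree}
There is an absolute constant $L_0$ such that, for every $L\ge L_0$, there exists a splitting tree with the following
properties.
\begin{description}
\item[(a)] At the root, $g$ and $h$ are not proportional.
\item[(b)] At every node, $g$ and $h$ belong to $\mathcal C_L$.
\item[(c)] At every leaf, $g$ and $h$ are multiples of the same vector $v^i$.
\item[(d)] The total weight $w_n$ of the nodes of depth $n$ tends to zero as $n\to\infty$.
\end{description}
\end{prop}

\begin{proof}
We describe a state by $g$ and the vector of ratios $r=(h_1/g_1,h_2/g_2,h_3/g_3)$. We call it \emph{matched} if $r$ is a
multiple of $\one$. We say that it has \emph{gap} $|\delta|$ if $r=\varrho\one+\delta e_l$ for some $\varrho\in\R$,
$\delta\ne0$ and $l$. If, in addition, $g$ is a multiple of $\one$, we call it \emph{standard}.

Splittings are preserved by permutations of the three coordinates and by the maps
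\begin{equation}\label{sym}
(g,h)\mapsto\lambda\,(g,\varrho g+\delta h),\qquad\lambda>0,
\end{equation}
which send $r$ to $\varrho\one+\delta r$. Every standard state is the image of $(\one,e_1)$ under these operations.

\vspace{2mm}\noindent{\itshape Step 1. Reduction of the gap.}
Put $\varepsilon:=1/10$, $\omega:=2-\varepsilon$ and $\beta:=2/\omega=20/19$. We split $(\one,e_1)$ in the direction $2$,
with equal weights, into
\begin{align}
g&=(\omega,1,1),& r&=(\beta,0,\tfrac12),\label{st1}\\
g&=(\varepsilon,1,1),& r&=(0,0,-\tfrac12).\label{st2}
\end{align}
The corresponding vectors $h$ are $(2,0,\frac12)$ and $(0,0,-\frac12)$, so \eqref{split} holds. Next, we split
\eqref{st1} in the direction $3$, with equal weights, into
\begin{align}
g&=(\omega^2,\varepsilon,1),& r&=\tfrac12\one+\beta(\beta-\tfrac12)\,e_1,\label{st3}\\
g&=(\omega\varepsilon,\omega,1),& r&=\tfrac12\one-\tfrac12\beta\,e_2.\label{st4}
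\end{align}
The mean of the two vectors $g$ is $(\omega,1,1)$. The vectors $h-\frac12g$ are $(2\omega(\beta-\frac12),0,0)$ and $(0,-1,0)$.
Their mean is $(\omega(\beta-\frac12),-\frac12,0)$, which is the value of $h-\frac12g$ in \eqref{st1}. Thus \eqref{split}
holds again. The states \eqref{st2}, \eqref{st3} and \eqref{st4} have the gaps $1/2$, $210/361$ and $10/19$. All three are
smaller than $3/5$.

\vspace{2mm}\noindent{\itshape Step 2. Return to standard states.}
Let a state with vectors $g$ and $r$, a direction $k$, and a number $\Lambda>1$ be given. Put $\eta:=1/20$ and
$p:=(1-\eta)/(\Lambda-\eta)\in(0,1)$, so that
\[
p\Lambda+(1-p)\eta=1,\qquad p\Lambda>1-\eta .
\]
We define two children. The first has weight $1-p$. It is obtained by multiplying the components $g_j$, $j\ne k$, by
$\eta$, and replacing $r$ by $r_k\one$; hence it is matched. The second has weight $p$. It is obtained by multiplying
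the components $g_j$, $j\ne k$, by $\Lambda$, and replacing $r$ by
\[
r_k\one+\frac{r-r_k\one}{p\Lambda}.
\]
Both children keep $g_k$ and $r_k$, and the means of $g$ and of $h-r_kg$ are unchanged. So this is a splitting. If the
given state has a gap, then so does the second child, and the gap has grown by a factor of at most $20/19$.

Now let $g$ belong to one of the states \eqref{st2}--\eqref{st4}, and set $\Lambda_k:=20g_k>1$ for $k=1,2,3$. We apply the
above splitting with $(k,\Lambda)=(1,\Lambda_1)$, $(2,\Lambda_2)$, $(3,\Lambda_3)$ in turn, each time continuing with the
second child. The component $g_j$ becomes $g_j\Lambda_1\Lambda_2\Lambda_3/\Lambda_j=\Lambda_1\Lambda_2\Lambda_3/20$, which does
not depend on $j$. The last state is therefore standard, and its gap is at most $\frac35(\frac{20}{19})^3<\frac34$.

We have obtained a finite splitting tree $\mathcal T$ of depth $5$ with root $(\one,e_1)$. It has nine matched leaves and
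three standard leaves, the latter with gaps less than $3/4$. Let $\gamma<1$ be the total weight of the standard
leaves. Let $K$ be the largest quotient $g_i/g_j$, and $R$ the largest value of $|r_i|$, over all nodes of $\mathcal T$.

\vspace{2mm}\noindent{\itshape Step 3. Iteration.}
We start from the root $g=\one$, $h=\one+\delta_0e_1$, where $\delta_0:=1/(12R)$. This gives (a). Using \eqref{sym} and
permutations, we attach a copy of $\mathcal T$ to the root, then a copy to each standard leaf of that copy, and so on.
The standard leaves of the $j$-th generation have total weight $\gamma^j$ and gaps at most $(3/4)^j\delta_0$.

In a copy attached to a state with $r=\varrho\one+\delta e_l$, every ratio differs from $\varrho$ by at most $R|\delta|$.
The number $\varrho$ is itself one of the ratios of that state. Hence, at every node,
\[
|r_i-1|\le R\,\delta_0\sum_{j\ge0}(3/4)^j=\tfrac13 .
\]
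It follows that $h$ has positive components, and that $g_i/g_j\le K$ and $h_i/h_j\le2K$ for all $i$ and $j$.

Put $L_0:=6K$ and let $L\ge L_0$. Every $v\in\R^3$ can be written as $v=\sum_iy_iv^i$ with
\[
y_i=\frac1L\Big(v_i-\frac{v_1+v_2+v_3}{3+L}\Big).
\]
For $v=g$ and $v=h$ we have $v_1+v_2+v_3\le6Kv_i$, so all $y_i$ are positive. This proves (b) for the nodes constructed
so far.

\vspace{2mm}\noindent{\itshape Step 4. Splitting of the matched states.}
Every leaf is now a matched state $(g,\varrho g)$, where $\varrho>0$ and $g=\sum_iy_iv^i$ with $y_i>0$. We split it in the
direction $1$ into
\[
g^i:=\frac{g_1}{v^i_1}\,v^i,\qquad h^i:=\varrho g^i,\qquad p_i:=\frac{y_iv^i_1}{g_1},\qquad i=1,2,3 .
\]
These states satisfy \eqref{split}, and they are the leaves of the final tree. So (b) and (c) hold. A node of depth
$n\ge5j+2$ descends from a standard leaf of the $j$-th generation. Thus $w_n\le\gamma^j$, which proves (d).
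\end{proof}

\vspace{3mm}\noindent
\textbf{Nonuniqueness for three phases.}
We now realize the tree by two sequences of simple coefficients.

\begin{thm}\label{three}
Let $L\ge L_0$. Suppose that $E_1,E_2,E_3\in\Sym$ and $\xi_1,\xi_2,\xi_3\in\R^d$ satisfy
\begin{equation}\label{dualbasis}
E_i\xi_k\cdot\xi_k=\delta_{ik},\qquad B_i:=E_1+E_2+E_3+LE_i>0,\qquad i,k=1,2,3 .
\end{equation}
Then there is a Borel map $a:\R^d\to\{B_1,B_2,B_3\}$ that has two different solutions from $(0,0)$.

In particular, uniqueness fails in $\R^3$ for a coefficient whose only values are
\[
{\rm diag}(1+L,1,1),\qquad{\rm diag}(1,1+L,1),\qquad{\rm diag}(1,1,1+L),
\]
and it fails for a diagonal coefficient with three values in every dimension $d\ge3$.
\end{thm}

\begin{proof}
For $v\in\mathcal C_L$ we put
\[
E(v):=\sum_{i=1}^3v_iE_i,\qquad\ell(v):=\frac{v_1+v_2+v_3}{3+L},\qquad M(v):=\frac{E(v)}{\ell(v)}.
\]
If $v=\sum_iy_iv^i$, then $M(v)=\sum_iy_iB_i/\sum_iy_i$. So all the matrices $M(v)$ lie in the triangle with vertices
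$B_1,B_2,B_3$, and they are uniformly positive definite. Moreover, $M(v)=B_i$ if $v$ is a multiple of $v^i$.

Consider a splitting in the direction $k$ in the tree of Proposition~\ref{tree}. By \eqref{dualbasis} and \eqref{split}, we
have $M(g^i)\xi_k\cdot\xi_k=g_k/\ell(g^i)$. Therefore
\begin{equation}\label{compat}
\sum_ip_i\,\frac{M(g)-M(g^i)}{M(g^i)\xi_k\cdot\xi_k}
=\frac1{g_k}\sum_ip_i\big(\ell(g^i)M(g)-E(g^i)\big)
=\frac{\ell(g)M(g)-E(g)}{g_k}=0 .
\end{equation}
The same computation applies to $h$. Thus \eqref{hom} holds for both families of matrices, with the same vector $\xi_k$
and the same weights.

We construct simple coefficients $a_n$ and $\widetilde a_n$ with common cells. Both are equal to $B_1$ outside the cube
$Q:=(-1,1)^d$. Each cell in $Q$ is labeled by a node $(g,h)$, and on that cell
\[
a_n=M(g),\qquad\widetilde a_n=M(h).
\]
For $n=0$, the only cell in $Q$ is $Q$ itself, labeled by the root. The matrices $E_i$ are linearly independent, so (a) implies
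that $a_0\ne\widetilde a_0$ in $Q$. The quadratic variations of $X$ before it leaves $Q$ then show that
$\PP^{a_0}\ne\PP^{\widetilde a_0}$. Fix a metric for the weak convergence of probability measures on the path space, and
let $3D>0$ be the distance between these two laws.

To pass from $n-1$ to $n$, we treat one after another the finitely many cells whose labels are not leaves. Let $\Pi$ be such a
cell, and let its label be split in the direction $k$ with the weights $p_i$. We laminate both coefficients in $\Pi$ with the
vector $\xi_k$, the weights $p_i$ and the same frequency $N$, and we label the layers by the corresponding children. By
\eqref{compat} and Lemma~\ref{laminate}, the frequencies can be chosen successively so large that
\begin{equation}\label{close}
{\rm dist}\big(\PP^{a_n},\PP^{a_{n-1}}\big)\le2^{-n}D,\qquad
{\rm dist}\big(\PP^{\widetilde a_n},\PP^{\widetilde a_{n-1}}\big)\le2^{-n}D .
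\end{equation}
We can also arrange that, in each such $\Pi$, the layers with index $i$ have total volume at most $(1+2^{-n})\,p_i\,|\Pi|$.

After step $n$, the cells labeled by nodes of depth $n$ have total volume at most
\[
|Q|\,w_n\prod_{j\ge1}(1+2^{-j}),
\]
which tends to zero by (d). Every other cell in $Q$ is labeled by a leaf. On such a cell, by (c), the two coefficients are
equal to the same matrix $B_i$, and they are never changed again. Hence $a_n$ and $\widetilde a_n$ converge almost
everywhere to one and the same Borel map $a:\R^d\to\{B_1,B_2,B_3\}$.

By Lemma~\ref{limit}, the sequences $\{\PP^{a_n}\}$ and $\{\PP^{\widetilde a_n}\}$ have limit points, and these are solutions
for $a$ from $(0,0)$. By \eqref{close}, their distance is at least $3D-2D>0$.

For the last assertion, take $\xi_k=e_k$, $E_1=e_1\otimes e_1$, $E_2=e_2\otimes e_2$ and $E_3=I-E_1-E_2$.
\end{proof}

Theorem~\ref{three} yields a general obstruction for linear spaces. Geometrically, its hypothesis says that the base
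$\cK(\cL)$ has a corner.

\begin{cor}\label{corner}
Let the linear space $\cL\subset\Sym$ contain a positive definite matrix. Suppose that there is $M_0\in\cL\setminus\{0\}$,
$M_0\ge0$, such that the restrictions to $V:=\ker M_0$ of the quadratic forms in $\cL$ span a space of dimension at
least two. Then uniqueness fails for a coefficient with three values in $\cL$. In particular, $\cL$ is not a uniqueness
space.
\end{cor}

\begin{proof}
Choose a two-dimensional space of restricted forms that contains a positive definite one. Its nonnegative elements form a
closed sector of opening less than $\pi$. The interior points of the sector are positive definite on $V$, and its boundary
points are singular. Let $F_1,F_2\in\cL$ be matrices whose restrictions generate the two boundary rays.

Each of these two restrictions has a nonzero null vector, on which the other one is positive, because $F_1+F_2$ is positive
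definite on $V$. So there are $\xi_1,\xi_2\in V$ with $F_i\xi_k\cdot\xi_k=\delta_{ik}$ for $i,k=1,2$. Pick $\xi_3$ with
$M_0\xi_3\cdot\xi_3=1$. Subtracting multiples of $M_0$ from $F_1$ and $F_2$, which does not change their restrictions, we may
assume that $F_1\xi_3\cdot\xi_3=F_2\xi_3\cdot\xi_3=0$.

Put $E_1:=\varepsilon F_1$, $E_2:=\varepsilon F_2$, $E_3:=M_0$, and multiply $\xi_1$ and $\xi_2$ by $\varepsilon^{-1/2}$. Then
the first condition in \eqref{dualbasis} holds. With $L=L_0$, each $B_i$ has the form $\lambda M_0+\varepsilon F$, where
$\lambda\ge1$ and $F$ do not depend on $\varepsilon$, and $F$ is positive definite on $V$. The block of this matrix on
$V^\perp$ is positive definite for small $\varepsilon$, and its Schur complement is $\varepsilon F|_V+O(\varepsilon^2)$.
Hence $B_i>0$ for small $\varepsilon>0$, and Theorem~\ref{three} applies.
\end{proof}

\vspace{3mm}\noindent
\textbf{Diagonal spaces and symmetry classes.}
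For two natural families of spaces, Corollaries~\ref{round} and~\ref{corner} cover all cases.

\begin{thm}\label{classify}
Let the linear space $\cL\subset\Sym$ contain a positive definite matrix.
\begin{description}
\item[(i)] If $\cL$ consists of diagonal matrices, then it is a uniqueness space if and only if $\dim\cL\le2$.
\item[(ii)] If $I\in\cL$ and $M^2\in\cL$ for all $M\in\cL$, then $\cL$ is a uniqueness space if and only if every
$M\in\cL$ has at most two distinct eigenvalues.
\item[(iii)] If $\cL$ is the space of symmetric matrices commuting with a subgroup $\mathcal G$ of $O(d)$, then it is a
uniqueness space if and only if $\R^d$ is the sum of at most two irreducible $\mathcal G$-invariant subspaces.
\end{description}
\end{thm}

\begin{proof}
(i) By Corollary~\ref{round}, we only need to consider $\dim\cL\ge3$. Let $M_0$ be an extreme point of $\cK(\cL)$, and
suppose that the form of $N\in\cL$ vanishes on $\ker M_0$. The matrix $N':=N-(\tr N)M_0$ is diagonal and traceless, and its
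entries vanish wherever those of $M_0$ do. Thus $M_0\pm\varepsilon N'\in\cK(\cL)$ for small $\varepsilon$, which forces
$N'=0$. The restriction map therefore has the kernel $\R M_0$, and its range has dimension $\dim\cL-1\ge2$.
Corollary~\ref{corner} applies.

(ii) By polarization, $\cL$ contains $MN+NM$ for all $M,N\in\cL$. So it contains all polynomials in $M$, and in particular
the spectral projections of $M$. If some $M\in\cL$ has three distinct eigenvalues, with projections $P_1,P_2,P_3$, then
the forms $P_1$ and $P_2$ are linearly independent on $\ker P_3$. Corollary~\ref{corner} applies with $M_0=P_3$.

Conversely, suppose that no element has three distinct eigenvalues. Let $\cL_0$ be the space of traceless elements of
$\cL$. By Corollary~\ref{round}, we may assume that $\dim\cL_0\ge2$. Every $M\in\cL_0\setminus\{0\}$ has exactly two distinct
eigenvalues, of opposite signs. Hence
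\begin{equation}\label{minpoly}
M^2=\alpha(M)I+\beta(M)M,\qquad\alpha(M)=\frac{\tr M^2}{d},
\end{equation}
with a real number $\beta(M)$.

We claim that $\beta$ is linear. Let $m_1,m_2,\dots$ be linear coordinates on $\cL_0$. The coordinates of $M^2-\alpha(M)I$
are quadratic forms $Q_j=\beta m_j$. The polynomial identity $m_2Q_1=m_1Q_2$ shows that $Q_1=\widetilde\beta m_1$ for a
linear form $\widetilde\beta$. Then $m_1Q_j=m_jQ_1$ gives $Q_j=\widetilde\beta m_j$ for all $j$, so that $\beta=\widetilde\beta$.

By \eqref{minpoly}, $I+M\ge0$ if and only if the negative root of $\lambda^2-\beta(M)\lambda-\alpha(M)$ is at least $-1$.
This means that $\alpha(M)-\beta(M)\le1$. Consequently,
\[
\cK(\cL)=\big\{d^{-1}(I+M):\ M\in\cL_0,\ \alpha(M)-\beta(M)\le1\big\}.
\]
Since $\alpha$ is a positive definite quadratic form and $\beta$ is linear, this set is an ellipsoid.
Corollary~\ref{round} applies.

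(iii) The space $\cL$ satisfies the hypotheses of (ii). The eigenspaces of its elements are $\mathcal G$-invariant, and the
orthogonal projection onto any $\mathcal G$-invariant subspace belongs to $\cL$. So $\cL$ contains a matrix with at least
three distinct eigenvalues if and only if $\R^d$ is the orthogonal sum of three nonzero invariant subspaces. This happens
exactly when a decomposition of $\R^d$ into irreducible subspaces has at least three terms.
\end{proof}

\begin{oss}{\upshape
Let $\mathcal G$ be generated by the multiplication by $i$ on $\mathbb C^n=\R^{2n}$. Theorem~\ref{classify}(iii) then says that
all measurable, bounded, uniformly elliptic operators $\sum_{j,k}a^{j\bar k}(z)\,\partial_{z_j}\partial_{\bar z_k}$ with
Hermitian coefficients are well posed if and only if $n\le2$. Thus the planar uniqueness theorem has an exact counterpart in
complex dimension two.

For bounded sets of matrices, a gap remains between our two criteria. The three diagonal $3\times3$ matrices of
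Theorem~\ref{three} lie on a circle, and the smallest eigenvalue attained on this circle is $1-L/3$. Every arrangement of
these phases is therefore well posed for $0<L<3$, while some arrangement is not for $L\ge L_0$. We do not know what happens
for the intermediate values of $L$.}
\end{oss}

\end{document}
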